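\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{parag}[subsection]{}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ov}{\overline}

\title{The Conjugate Filtration and Ogus's Conjecture\\ for Almost All Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ogus conjectured that a de Rham class on a variety over a number field is a Hodge class as soon as it is a crystalline Tate class at almost every prime. We prove this for all powers of almost all hypersurfaces over $\Q$ of given dimension and degree. More generally, in a family over an open subset of the line with full symplectic or orthogonal monodromy, it holds for the tensor powers of the cohomology with $O(h^\kappa)$ exceptions among the rational points of logarithmic height at most $h$. Under a condition on the Hodge numbers, the same bound holds for algebraic points of all degrees together. The method also shows that the Noether--Lefschetz locus of a Lefschetz pencil of surfaces of degree at least five has finitely many points of bounded height. These results follow from a bound for the number of fibers whose conjugate filtrations, as the prime varies, satisfy an algebraic relation. The proof combines the logarithmic Cartier isomorphism with an interpolation determinant.
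\end{abstract}

\tableofcontents

\section{Introduction}

\begin{parag}
In \cite{Fer1,Fer2,Fer3}, Fersi extends the Cartier transform of Ogus and Vologodsky \cite{OV} to log smooth schemes. The geometric model for this theory is the conjugate filtration. In characteristic $p$, the de Rham cohomology of a semistable family carries a horizontal filtration whose graded pieces are, by the logarithmic Cartier isomorphism \cite{Kato}, the Frobenius pullbacks of the Hodge bundles. These constructions involve a single prime. The questions for which Katz \cite{Katz72} and Ogus \cite{Ogus} studied the conjugate filtration involve all primes at once: they ask what the reductions of a variety remember about its Hodge theory. This article addresses Ogus's question. From the logarithmic theory we use only the Cartier isomorphism, which shows that the conjugate filtration of a family has degree $O(p)$.
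\end{parag}

\begin{parag}\label{introOgus}
Let $X$ be a smooth projective variety over a number field $E$. For almost all primes $\fq$ of $E$, the space $H^{2j}_{\mathrm{dR}}(X)\otimes_E E_\fq$ carries the semilinear crystalline Frobenius $\Phi$. A class $\xi\in H^{2j}_{\mathrm{dR}}(X)$ is \emph{absolutely Tate} if $\Phi(\xi)=p^j\xi$ for all but finitely many $\fq$, where $p$ is the residue characteristic. Algebraic classes have this property. We say that $X$ \emph{satisfies Ogus's conjecture} if, over every finite extension of $E$, every absolutely Tate class $\xi$ is a Hodge class, i.e.\ $(2\pi i)^{-j}\xi$ is rational of type $(j,j)$ for every complex embedding (\cite{Ogus}, \cite{And04} 7.4).

Ogus proved the conjecture for abelian varieties with complex multiplication and for Fermat hypersurfaces. Tang \cite{Tang} proved it for many more abelian varieties, using Bost's algebraization theorem \cite{Bost}. For a general variety one can sometimes exclude absolutely Tate classes by showing that $p^j$ is not an eigenvalue of Frobenius. This argument already fails on $X\times X$, where Frobenius always has a large commutant. A specialization argument meets another obstacle. The finite set of primes omitted in the definition is not bounded in terms of $X$, so conditions imposed on a fiber at finitely many primes give no information, and a sieve does not apply.
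\end{parag}

Our main result for hypersurfaces is the following.

\begin{theorem}[\ref{proofhyp}]\label{introhyp}
Fix $w\ge1$ and $d\ge3$ with $(w,d)\ne(2,3)$, and let $m=\binom{d+w+1}{w+1}$. There is a constant $\kappa$ with the following properties.
\begin{enumerate}
\item Consider the forms of degree $d$ in $w+2$ variables whose $m$ coefficients are integers of absolute value at most $H$. All but $O(H^{m-1}(\log H)^\kappa)$ of them define a smooth hypersurface all of whose powers satisfy Ogus's conjecture.
\item Let $(X_t)$ be a Lefschetz pencil over $\Q$ of hypersurfaces of degree $d$ in $\mathbb{P}^{w+1}$. For all but $O(h^\kappa)$ numbers $t\in\Q$ of logarithmic height at most $h$, all powers of $X_t$ satisfy Ogus's conjecture. If $w\ge3$ and $d\ge w+3$, this holds with $\Qb$ in place of $\Q$.
\item If $w=2$ and $d\ge5$, there are only $O(h^\kappa)$ numbers $t\in\Qb$ of logarithmic height at most $h$ for which $X_t$ has geometric Picard number greater than one.
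\end{enumerate}
\end{theorem}

The statements over $\Qb$ place no bound on the degree of $t$. They show, for example, that only finitely many roots of unity are exceptional.

\begin{parag}
We now describe the general results. Consider a smooth projective family over an open subset $L$ of $\mathbb{A}^1_\Q$, and a summand $\cH$ of its middle de Rham cohomology whose connected algebraic monodromy group is the full symplectic or special orthogonal group (\ref{setup}). For $t\in L(\Qb)$, the conjugate filtration modulo a prime $\fp$ is a point $C_\fp(t)$ of the reduction of a flag variety $\cF_t$ attached to $\cH_t$. An analogue modulo primes of Grothendieck's period conjecture (compare \cite{Rosen}) suggests that, for a general $t$, these points satisfy no algebraic relation. We call a closed subset of $\cF_t$ an \emph{$\varepsilon$-relation} if it contains $C_\fp(t)$ for all $\fp$ above a set of rational primes of lower density at least $\varepsilon$.
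\end{parag}

\begin{theorem}[\ref{thmA} and \ref{thmB}]\label{introrel}
Let $h\ge1$ and $0<\varepsilon\le1$.
\begin{enumerate}
\item Fix $d\ge1$. There are $O((h/\varepsilon^2)^\kappa)$ points $t\in L(\Q)$ of height at most $h$ at which some hypersurface of degree $d$ in $\cF_t$ is an $\varepsilon$-relation.
\item Fix a closed subset $Z$ of codimension at least two in the flag variety. There are $O((h/\varepsilon^2)^\kappa)$ points $t\in L(\Qb)$ of height at most $h$ at which some translate of $Z$ is an $\varepsilon$-relation.
\end{enumerate}
The exponent $\kappa$ and the implied constants depend only on the family and on $d$ or $Z$.
\end{theorem}

The hypersurface or the translate may depend arbitrarily on $t$, and its height is not bounded. This is what the application requires, since nothing is known about the height of an absolutely Tate class. Using invariant theory, we deduce in \ref{thmtensor} that, outside such an exceptional set, a tensor of any degree is invariant under the connected monodromy group as soon as its reductions lie in the middle step of the conjugate filtration. This hypothesis is a condition modulo $p$ only, and is weaker than being absolutely Tate.

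\begin{parag}
For algebraic cycles, the closest earlier result is Masser's bound, polynomial in $h$, for the jumps of the endomorphism ring in a family of abelian varieties at points of bounded degree \cite{Masser}. For general families, Andr\'e \cite{And96} and Maulik--Poonen \cite{MP} construct fibers whose Picard number does not jump. Over a curve, the theorem of Cadoret and Tamagawa \cite{CT} gives finiteness of the jumps at points of bounded degree. These arguments use $\ell$-adic cohomology, or a fixed prime, and do not apply to absolutely Tate classes. Part 3 of \ref{introhyp} is a step toward the finiteness predicted by the Zilber--Pink conjecture in the form of \cite{BKU}.

We do not prove Ogus's conjecture for every fiber, and our argument does not decide whether a given rational fiber is exceptional. We also say nothing about Hodge classes that are not known to be absolutely Tate.
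\end{parag}

\begin{parag}
The proof of \ref{introrel} runs as follows. Suppose that there are many exceptional points. Extend the relation at each of them horizontally, and form the matrix of the jets of order $n$ of polynomials along these formal leaves. Section 4 shows that this matrix has nearly maximal rank, and bounds the height of its minors. Modulo a prime $p>n$, a single gauge transformation of degree $O(p)$ makes the conjugate filtration constant (section 3). It moves all the leaves into one proper subvariety, so the rank drops (section 5). This happens for so many primes that the product formula is violated. The set of points stays fixed while $n$ tends to infinity, so the heights of the relations and the omitted primes play no role. Sections 6 and 7 contain the application to tensors.

Several ingredients are classical. The rank estimate is a form of Shidlovsky's lemma at several points, as in \cite{BB}. The bound on denominators is the $G$-function property of Gauss--Manin connections \cite{And89}. Playing the product formula against information at all large primes goes back, for differential equations, to \cite{CC} and \cite{Bost}; for determinants it is also the principle of \cite{Sal}. Treating $x^p$ as an independent variable is Stepanov's method, which was applied to solutions of differential equations modulo a single prime in \cite{HB} and \cite{GW}.
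\end{parag}

\section{Notations}

\begin{parag}
A prime $\fp$ of $\Qb$ is a maximal ideal of its ring of integers. We write $p$ for its residue characteristic and $k$ for its residue field. A finite collection of objects of finite type over $\Qb$ has a reduction modulo $\fp$ for $p$ large, and two choices of models agree for $p$ large. We use such reductions without comment.
\end{parag}

\begin{parag}
The height of $\alpha\in E^s$, for a number field $E$, is $h(\alpha)=\sum_v\log\max(1,|\alpha_1|_v,\dots,|\alpha_s|_v)$. The absolute values are normalized so that the product formula holds and $h$ does not depend on $E$. A set $\cP$ of primes has lower density at least $\varepsilon$ if $\sum_{p\in\cP,\,p\le X}\log p\ge(\varepsilon-o(1))X$.
\end{parag}

\begin{parag}
The constants $c,c_1,c_2,\dots$ and $\kappa$ are positive. They depend only on the family fixed in \ref{setup} and on the data called $\cV$, $d$ and $Z$ below. In sections 4 and 5, the symbols $O(1)$ and $o(1)$ and the word ``large'' refer to an integer $n$ or a prime $p$, and may depend on all other data.
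\end{parag}

\section{The conjugate filtration of a family}

\begin{parag}\label{setup}
Let $B$ be a dense open subset of $\mathbb{A}^m_\Q$, with coordinates $x$ and $u=(u_2,\dots,u_m)$. Let $f:X\to B$ be smooth and projective, with geometrically connected fibers of dimension $w$. Let $\cH$ be a direct summand of $R^wf_*\Omega^\bullet_{X/B}$, of rank $r$, cut out by a self-adjoint projector that is the class of a relative algebraic correspondence. Cup product is a perfect horizontal pairing on $\cH$.

Let $V$ be a $\Qb$-vector space of dimension $r$ with a perfect $(-1)^w$-symmetric pairing. Put $G=\mathrm{Sp}(V)$ if $w$ is odd. If $w$ is even, put $G=\mathrm{SO}(V)$ and assume $r=3$ or $r\ge5$. Thus $G$ is connected and almost simple. Write $L_u=B\cap(\mathbb{A}^1\times\{u\})$. We assume throughout:
\begin{itemize}
\item[(M)] For $u$ in a dense open subset of $\mathbb{A}^{m-1}(\mathbb{C})$, the Zariski closure of the monodromy group of $\cH$ on $L_u$ contains $G$.
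\end{itemize}
The reader interested only in a single pencil may take $m=1$.

Let $r_j$ be the rank of the $j$th graded piece of the Hodge filtration of $\cH$. At least two of the $r_j$ are nonzero, because the monodromy is infinite. The indices $j$ with $r_j\neq0$ are consecutive, by Griffiths transversality and irreducibility. In particular $r_{w/2}\ne0$ if $w$ is even. Let $\cF$ be the variety of increasing filtrations $C$ of $V$ such that $\dim C_j/C_{j-1}=r_j$ and $C_j^\perp=C_{w-j-1}$. It is projective and homogeneous under $G$. We fix a point $C^0\in\cF(\Qb)$. We define $\cF_t$ in the same way from the fiber $\cH_t\otimes\Qb$.
\end{parag}

\begin{parag}\label{mazur}
In characteristic $p$, the conjugate filtration $C_j$ is the image of the cohomology of $\tau_{\le j}\Omega^\bullet$. It is horizontal and compatible with products \cite{Katz70,Katz72}. We recall Mazur's theorem (\cite{BO} 8.26). Suppose that a smooth projective variety over $k$ has torsion free crystalline cohomology $M$ and degenerate Hodge spectral sequence. Then the $j$th steps of the Hodge and conjugate filtrations of $M/pM$ are the images of $\Phi^{-1}(p^jM)$ and $M\cap p^{-j}\Phi(M)$ respectively. This applies to the fibers of $f$ for $p$ large. The projector commutes with $\Phi$, so the conjugate filtration induces a horizontal self-dual filtration $C$ of the reduction of $\cH$, with graded ranks $r_j$. Its value at $t$ modulo $\fp$ is denoted by $C_\fp(t)\in\cF_t(k)$.
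\end{parag}

\begin{parag}\label{model}
Shrinking $B$ removes a bounded number of points from a general line $L_u$, which will not affect our statements. We may therefore assume that $f$, $\cH$ and its perfect pairing extend over $\Z[1/N][x,u,1/\Delta]$, where $\Delta\in\Z[x,u]$ is nonzero modulo every $p\nmid N$, and that $B$ is the generic fiber of this base. We may also assume that $\cH$ has a basis over this ring, which we call the \emph{rational frame}, and that in this frame the horizontal sections along $L_u$ satisfy
\[
\partial_xY=\Delta^{-1}M_1Y
\]
for a matrix $M_1$ over $\Z[x,u]$. For $t\in L_u(\Qb)$, let $Y_t\in \mathrm{GL}_r(\Qb[[x-t]])$ be the solution with $Y_t(t)=1$.
\end{parag}

\begin{lemma}\label{taylor}
Suppose that $h\ge1$ and $h(t,u)\le h$. For $e,n\ge1$, the vector formed by the coefficients of order $<n$ of all monomials of degree at most $e$ in the entries of $Y_t$ has height at most $c_1(e+h)n$. If $n$ is large, these coefficients are integral at all primes $p>n$.
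\end{lemma}

\begin{proof}
The $i$th coefficient of $Y_t$ is the value at $(t,u)$ of $M_i/(i!\,\Delta^i)$, where
\[
M_{i+1}=\Delta\,\partial_xM_i-i(\partial_x\Delta)M_i+M_iM_1 .
\]
This gives the last assertion. It also shows that $M_i$ is a matrix of integral polynomials of degree at most $ci$, whose coefficients have absolute values summing to at most $c^i\,i!$.

Let $p\nmid N$. On the $p$-adic completion of the base, lift Frobenius by raising the coordinates to the $p$th power. The crystalline Frobenius of $\cH$ is integral, and so is $p^w$ times its inverse, by duality. Let $\Phi_j$ be its $j$th iterate and put $Y(\xi)=\sum M_i\xi^i/(i!\,\Delta^i)$. Horizontality of $\Phi_j$ gives
\[
Y(\xi)=\Phi_j(x+\xi)\cdot(F^{j*}Y)\big((x+\xi)^{p^j}-x^{p^j}\big)\cdot\Phi_j(x)^{-1}.
\]
Modulo $\xi^{p^j}$, the argument of the middle factor is divisible by $p$, so this factor is integral. Hence $p^{wj}M_i/i!$ is $p$-integral for $i<p^j$. With $d_n=\mathrm{lcm}(1,\dots,n)^{2w}$, it follows that $N^id_nM_i/i!$ has integral coefficients for $i<n$.

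There are therefore numbers $\beta_v\ge1$ with $\sum_v\log\beta_v\le ch$ such that the $i$th coefficient of $Y_t$, for $i<n$, has size at most $\beta_v^i$ at an infinite place and at most $|d_n|_v^{-1}\beta_v^i$ at a finite place. A coefficient of order $<n$ of a product of at most $e$ series is a sum of at most $2^{n+e}$ products of coefficients, of total order $<n$. Since $\log d_n\le cn$, the bound follows.
\end{proof}

\begin{parag}\label{cover}
We now choose geometric data, first for the line $L_u$ over an algebraic closure of $\Q(u_2,\dots,u_m)$. There are a finite cover $\pi:\ov{L}'\to\mathbb{P}^1$ by a smooth connected curve of genus $g$, and an effective divisor $D_0$ on $\mathbb{P}^1$ whose support contains $\mathbb{P}^1\setminus L_u$, with the following properties. Here $D=\pi^*D_0$ and $L'=\ov{L}'\setminus D$.
\begin{enumerate}
\item[(a)] The map $\pi$ is \'etale on $L'$, and the pullback of $f$ to $L'$ extends to a projective semistable family $\ov f$ over $\ov{L}'$ \cite{KKMS}. We denote its logarithmic de Rham complex by $\omega^\bullet$.
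\item[(b)] There is an isometry $\cH_{|L'}\simeq V\otimes\cO_{L'}$, which we call the \emph{isometric frame}.
\item[(c)] The matrices relating the two frames, and the projection of $R^w\ov f_*\omega^\bullet$ to $V\otimes\cO$, have poles bounded by $D$.
\item[(d)] Each $R^{w-j}\ov f_*\omega^j$ is an iterated extension of line bundles $\mathcal{M}$ with $\deg\mathcal{M}(D)\ge2g$.
\end{enumerate}
Conditions (c) and (d) are obtained by replacing $D_0$ with a multiple. We use here that the sheaves $R^i\ov f_*\omega^j$ are locally free and that the Hodge spectral sequence degenerates \cite{Ste}.

By spreading out, there is a dense open subset $U$ of $\mathbb{A}^{m-1}_\Q$ such that, for every $u\in U(\Q)$, the monodromy on $L_u$ is as in (M) and such data exist over $\Qb$, with $\deg\pi$ and $\deg D_0$ independent of $u$.

From now on we fix $u\in U(\Q)$ and these data, and write $L=L_u$. We discard the at most $\deg D_0$ points of $L$ that lie in $D_0$. Above each remaining point $t$ we choose a point $t'\in L'$, and use the isometric frame at $t'$ to identify $\cH_t\otimes\Qb$ with $V$ and $\cF_t$ with $\cF$.
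\end{parag}

\begin{proposition}\label{gauge}
Let $p$ be large and let $S$ be a finite subset of $L'(k)$. There are a function $q\in H^0(\ov{L}'_k,\cO(c_2pD))$ that does not vanish on $S$, and a morphism $\gamma$ from the open subset $q\ne0$ of $L'_k$ to $G_k$, such that the entries of $q\gamma$ lie in $H^0(\ov{L}'_k,\cO(c_2pD))$ and $C=\gamma\, C^0$.
\end{proposition}

\begin{proof}
The reduction of $\ov f$ is log smooth and of Cartier type. By the logarithmic Cartier isomorphism (\cite{Kato} 4.12), the terms of its conjugate spectral sequence are the Frobenius pullbacks $F^*R^i\ov f_*\omega^j$. They are locally free and their ranks add up to the rank of the abutment, so the sequence degenerates. By \ref{cover}(d), each step of the conjugate filtration of $R^w\ov f_*\omega^\bullet$, twisted by $pD$, is an iterated extension of line bundles $\mathcal{M}(D)^{\otimes p}$ of degree at least $2g$. It is therefore generated by its global sections. By \ref{cover}(c), the subbundle $C_j$ of $V\otimes\cO_{L'_k}$ is generated by vectors with coordinates in $H^0(\cO(2pD))$. As $k$ is infinite, we can choose such vectors that form a basis of $C_j$ at every point of $S$.

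Choose a self-dual grading $V_k=\bigoplus V_j$ with $\dim V_j=r_j$ such that, for all $j$, the space $V_{>j}$ is complementary to $C_j$ at every point of $S$. Let $q$ be the product of the determinants of the projections $C_j\to V_{\le j}$ in the chosen bases. Where $q\ne0$, the flag $C$ lies in the big cell of $\cF$ defined by the grading. So there is a unique section $\gamma_1$ of the unipotent radical of the stabilizer of $(V_{>j})$ in $G$ that carries $(V_{\le j})$ to $C$. Its restriction to $V_j$ is the restriction of the inverse of the projection $C_j\to V_{\le j}$. Cramer's rule gives the required bound, with $c_2=2r^2$. Finally, multiply $\gamma_1$ on the right by an element of $G(k)$ that carries $C^0$ to $(V_{\le j})$.
\end{proof}

\section{An interpolation determinant}

\begin{parag}\label{jets}
In this section $\cV$ is either a tensor power $\cH^{\otimes l}$ or the direct sum $\cH^{\oplus r}$; in the second case we put $l=1$. Let $z=(z_1,\dots,z_\nu)$ be the coordinates on $\cV$ given by the rational frame. Let $T$ be a finite subset of $L(\Qb)$. For each $t\in T$, let $v_t\in\cV_t\otimes\Qb$ be a vector, and let $z_t(x)\in\Qb[[x-t]]^\nu$ be its horizontal extension.

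Let $P(a,b)$ be the space of polynomials over $\Qb$ of degree $<a$ in a variable $y$ and of total degree at most $b$ in $z$. We fix $b\ge1$ and $a\in\{1,b\}$. For $F\in\Qb(x)\otimes P(a,b)$, put
\[
F_t=F(x,t,z_t(x))\in\Qb((x-t)).
\]
For $T'\subset T$, let $R(T')$ be the rank over $\Qb(x)$ of the map $F\mapsto(F_t)_{t\in T'}$.

Using instead the coordinates of the isometric frame, consider the subset
\[
W_T=\bigcup_{t\in T}\{t\}\times Gv_t
\]
of $\mathbb{A}^1\times\mathbb{A}^\nu$. Let $H_T(a,b)$ be the dimension of the restriction of $P(a,b)$ to $W_T$.
\end{parag}

\begin{lemma}\label{hilb}
We have $H_T(a,b)\le R(T)\le a\binom{b+\nu}{\nu}$.
\end{lemma}

\begin{proof}
The second inequality is clear. Extend scalars to $\Qb(L')$, acting on the component of index $t$ through expansion at $t'$. The rank cannot increase, and we can now compute it in the isometric frame. There the fundamental solution $\widetilde Y_t$ with value $1$ at $t'$ takes values in $G$. Its graph is Zariski dense in $L'\times G$, by analytic continuation and (M). So if $\varphi_i\in\Qb(L')$ are linearly independent over $\Qb$ and $\sum\varphi_i\otimes F_i$ lies in the kernel, then every $F_i$ vanishes on $W_T$. The rank over $\Qb(L')$ is thus $H_T(a,b)$.
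\end{proof}

\begin{parag}\label{balanced}
We call $T$ \emph{balanced} if it is nonempty, $|T|=bR(T)$, and $|T'|\le bR(T')$ for all $T'\subset T$. Any set with at least $ab\binom{b+\nu}{\nu}$ elements contains a balanced subset. Indeed, by \ref{hilb} we can take a minimal nonempty subset $T$ with $|T|\ge bR(T)$. Its nonempty proper subsets satisfy $|T'|<bR(T')$, and removing one point shows that $|T|=bR(T)$.

Let $J_n$ be the matrix of the linear map
\[
\Qb[x]_{<bn}\otimes P(a,b)\longrightarrow\prod_{t\in T}\Qb[x]/(x-t)^n,\qquad F\longmapsto(F_t)_{t\in T},
\]
in the monomial basis of the source and the bases $(x-t)^i$ of the target. It has $n$ rows for each $t\in T$.
\end{parag}

\begin{proposition}\label{rank}
If $T$ is balanced, then $J_n$ has rank at least $n|T|-O(1)$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the image of $\cO(L_{\Qb})\otimes P(a,b)$ in $\prod_t\Qb[[x-t]]$. It is a free $\cO(L_{\Qb})$-module of rank $R(T)$, stable under $\partial_x$. Fix a basis of $\Lambda$, and fix $R(T)$ monomials of $P(a,b)$ whose images are independent. Let $F\in\Lambda$ be a nonzero combination of these monomials, with polynomial coefficients of degree at most $A$. Suppose that every $F_t$ vanishes to order at least $n$. We show that $A\ge bn-O(1)$. It will follow that $J_n$ has rank at least $(bn-O(1))R(T)=n|T|-O(1)$.

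Let $\Lambda_1$ be the saturated submodule of $\Lambda$ generated by the derivatives of $F$. It is stable under $\partial_x$. If $s$ is its rank, then $\Omega=F\wedge\partial_xF\wedge\dots\wedge\partial_x^{s-1}F$ is nonzero. Let $T'$ be the set of $t$ for which the projection $\Lambda_1\to\Qb[[x-t]]$ is zero. Then
\[
s\le R(T)-R(T')\le|T\setminus T'|/b .
\]
For $t\notin T'$, the image of $\Lambda_1$ generates a nonzero ideal of $\Qb[[x-t]]$ that is stable under $\partial_x$, hence the unit ideal. The projection is therefore one of the coordinates of a basis of $\Lambda_1\otimes\Qb[[x-t]]$. Consequently $\Omega$ vanishes at $t$ to order at least $n-s$.

In the fixed basis of $\Lambda$, a nonzero coordinate of $\Omega$ is a rational function whose numerator has degree at most $sA+O(1)$. Counting its zeros gives $bs(n-s)\le sA+O(1)$. Since $1\le s\le R(T)$, the claim follows.
\end{proof}

\begin{proposition}\label{determinant}
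Let $T$ be balanced, with $h\ge1$ and $h(t,u)\le h$ for all $t\in T$. For each $t\in T$, let $\cP_t$ be a set of primes of lower density at least $\varepsilon$, and put $T_p=\{t\in T: p\in\cP_t\}$. Suppose that, for $n$ large and for every $\fp$ with $p>n$, the rows of $J_n$ belonging to $T_p$ have rank modulo $\fp$ at most
\[
c_3\,p\,R(T)/b .
\]
Then $b\le c_4h/\varepsilon^2$, where $c_4$ depends only on $c_1$, $c_3$ and $l$.
\end{proposition}

\begin{proof}
Let $E$ be a number field over which all the $t$ and $v_t$ are defined. The entries of $J_n$ in the rows belonging to $t$ are the coefficients of order $<n$ of the products of a power $x^i$ with $i<bn$, a power $t^j$ with $j<b$, and a monomial of degree at most $b$ in $z_t(x)$. Such a monomial is a polynomial of degree at most $lb$ in the entries of $Y_t$, with coefficients independent of $n$. By \ref{taylor}, the vector of all these entries has height at most $cbhn+O(1)$. The height of $v_t$ enters only through the term $O(1)$.

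Let $\delta$ be a nonzero minor of $J_n$ of maximal size $\rho$. By \ref{rank}, we have $n|T|-O(1)\le\rho\le n|T|$. Expanding the determinant, we get
\begin{equation}\label{upper}
\sum_v\log\max(1,|\delta|_v)\le\rho\,(cbhn+O(1))+\log\rho!\le(cbh+o(1))\,n^2|T| .
\end{equation}

Let $\fq$ be a prime of $E$ above $p>n$. For $n$ large, it is unramified and $J_n$ is integral at $\fq$. Since $R(T)=|T|/b$, the rank of $J_n$ modulo $\fq$ is at most $n|T\setminus T_p|+c_3p|T|/b^2$. By the theory of elementary divisors,
\[
\operatorname{ord}_\fq(\delta)\ge n|T_p|-c_3\,p\,|T|/b^2-O(1).
\]
Put $\lambda=\varepsilon b^2/(2c_3)$. We may assume that $\lambda>1$. For $p\le\lambda n$, the second term on the right has absolute value at most $\varepsilon n|T|/2$. Summing over the primes $\fq$ with $n<p\le\lambda n$ and using the prime number theorem, we obtain
\begin{equation}\label{lower}
\sum_\fq-\log|\delta|_\fq\ \ge\ \big(\varepsilon\lambda-1-\varepsilon\lambda/2-o(1)\big)\,n^2|T| .
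\end{equation}
By the product formula, the left side of \eqref{lower} is at most the left side of \eqref{upper}. Letting $n$ tend to infinity gives $\varepsilon^2b^2/(4c_3)\le cbh+1$.
\end{proof}

\section{Relations satisfied by the conjugate filtration}

\begin{definition}
Let $t\in L(\Qb)$. A closed subset of $\cF_t$ is an \emph{$\varepsilon$-relation at $t$} if there is a set $\cP_t$ of primes, of lower density at least $\varepsilon$, such that $C_\fp(t)$ lies in the reduction of this subset for every $\fp$ above a prime of $\cP_t$.
\end{definition}

\begin{parag}\label{columns}
We first rewrite the matrix $J_n$ modulo $\fp$, for $n$ large and $p>n$. Apply \ref{gauge} to the reductions of the points $t'$, for $t\in T$, and put
\[
\eta_t=\gamma^{-1}\widetilde Y_t\in G\big(k[x]/(x-t)^n\big),\qquad\zeta_t=\eta_tv_t .
\]
Since $C$ is horizontal, the flag $\widetilde Y_t^{-1}C$ has zero derivative modulo $(x-t)^{n-1}$. As $n<p$, it is constant modulo $(x-t)^n$. Hence
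\begin{equation}\label{const}
\eta_t\,C_\fp(t)=C^0\quad\text{in }\cF\big(k[x]/(x-t)^n\big).
\end{equation}

The vector $z_t(x)$ is obtained from $\zeta_t$ by applying $\gamma$ and then the change of frame. Both are matrices of functions on $L'_k$ that do not depend on $t$. Multiplication by the unit $q^{lb}$ does not change the rank of $J_n$, or of any block of its rows indexed by a subset of $T$. After this multiplication, every column of $J_n$ is a linear combination of vectors
\begin{equation}\label{span}
\big(\varphi\cdot F(t,\zeta_t)\big)_{t\in T},\qquad\varphi\in H^0(\ov{L}'_k,\cO(c_5bpD)),\quad F\in P(a,b)_k ,
\end{equation}
where $\varphi$ is expanded at $t'$. This follows from \ref{gauge} and \ref{cover}(c), and from the fact that $x^i$ has poles bounded by $bpD$ for $i<bn$.
\end{parag}

\begin{theorem}\label{thmB}
Let $Z\subset\cF$ be a closed subset of codimension at least two. For $u\in U(\Q)$, $h\ge1$ and $0<\varepsilon\le1$, there are at most $c(h/\varepsilon^2)^{r^2+1}$ points $t\in L_u(\Qb)$ with $h(t,u)\le h$ at which $g_tZ$ is an $\varepsilon$-relation for some $g_t\in G(\Qb)$.
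\end{theorem}

\begin{proof}
Take $\cV=\cH^{\oplus r}$, $a=1$ and $v_t=g_t\in\operatorname{End}(V)=V^{\oplus r}$. Let $T$ be a balanced set of such points. Then $H_T(1,b)$ is the affine Hilbert function of $G\subset\operatorname{End}(V)$. By \ref{hilb}, we have $b^{\dim G}\le cR(T)$.

Let $\Sigma\subset G$ be the inverse image of $Z$ under $g\mapsto g^{-1}C^0$. It has codimension at least two, so its affine Hilbert function is at most $cb^{\dim G-2}$. For the given $b$, this bound persists modulo large primes. If $t\in T_p$, then \eqref{const} shows that $\zeta_t^{-1}C^0=g_t^{-1}C_\fp(t)$ is a constant point of $Z(k)$. Thus $\zeta_t$ is a point of $\Sigma$ with values in $k[x]/(x-t)^n$. On $T_p$, the vectors \eqref{span} therefore depend only on $\varphi$ and on the restriction of $F$ to $\Sigma$. They span a space of dimension at most
\[
cbp\cdot b^{\dim G-2}\le c_3\,p\,R(T)/b .
\]
By \ref{determinant}, we get $b\le c_4h/\varepsilon^2$. So there is no balanced set for $b=\lfloor c_4h/\varepsilon^2\rfloor+1$, and the bound follows from \ref{balanced}.
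\end{proof}

\begin{parag}
Embed $\cF$ in the projective space of a tensor power $V^{\otimes l_0}$ by sending $C$ to the line $\iota(C)=\bigotimes_j\det C_j$. A \emph{hypersurface of degree $d$} is a proper subset of $\cF$ defined by an equation $\langle v,\iota(C)^{\otimes d}\rangle=0$, with $v\in V^{\otimes dl_0}$. Every proper closed subset lies in a hypersurface. A hypersurface saves only one power of $b$ in the proof above. For rational points, the relation $t^p=t$ saves the second.
\end{parag}

\begin{theorem}\label{thmA}
Let $d\ge1$. For $u\in U(\Q)$, $h\ge1$ and $0<\varepsilon\le1$, there are at most $c(h/\varepsilon^2)^\kappa$ points $t\in L_u(\Q)$ with $h(t,u)\le h$ at which some hypersurface of degree $d$ is an $\varepsilon$-relation.
\end{theorem}

\begin{proof}
Take $\cV=\cH^{\otimes dl_0}$ and $a=b$, and let $v_t$ be an equation of the hypersurface at $t$. Let $T$ be a balanced set of such points. Let $\ell$ be the linear form on $V^{\otimes dl_0}$ given by pairing with a generator of $\iota(C^0)^{\otimes d}$. It does not vanish identically on any of the irreducible varieties $Gv_t$. For $t\in T_p$, we have $\ell(\zeta_t)=0$ by \eqref{const}.

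The bundle $\pi_*\cO$ on $\mathbb{P}^1_k$ is a sum of $\deg\pi$ line bundles of degree at most zero. Hence the functions $\varphi$ in \eqref{span} lie in a sum of $\deg\pi$ spaces of the form $\theta\cdot k[x]_{\le cbp}$, with $\theta\in\cO(L'_k)$. Since $t$ is rational and $n<p$, we have
\[
x^p=t^p=t\quad\text{in }k[x]/(x-t)^n .
\]
We may therefore replace $x^p$ by the variable $y$. The vectors \eqref{span} are then combinations of the vectors $(\theta x^iF(t,\zeta_t))_t$ with $i<p$ and $F\in P(a',b)_k$, where $a'=c_6b$ for an integer $c_6$.

On $T_p$, these vectors vanish if $F$ is the reduction of a polynomial vanishing on $W_T$, and also if $F$ is a multiple of $\ell$. Multiplication by $\ell$ is injective on functions on $W_T$. So for $p$ large, the rank of the rows belonging to $T_p$ is at most
\begin{equation}\label{diff}
\deg\pi\cdot p\cdot\big(H_T(a',b)-H_T(a',b-1)\big).
\end{equation}

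We use the standard inequality
\[
b\,H_T(a',b)\le(b+\nu)\,H_T(a',b-1).
\]
To see it, pass to initial terms for an order compatible with the degree in $z$. Then $H_T(a',b)$ counts the monomials of degree at most $b$ in a set that is stable under division by the $z_i$. Homogenize with a variable $z_0$, and give the division of a monomial by $z_i$ a weight equal to the exponent of $z_i$. A monomial of degree $b$ emits total weight $b$, while a monomial of degree $b-1$ receives total weight at most $b+\nu$.

Clearly $H_T(a',b)\le c_6H_T(b,b)$. By \ref{hilb}, the quantity \eqref{diff} is thus at most $c_3pR(T)/b$. We conclude by \ref{determinant} and \ref{balanced}, with $\kappa=\nu+2$.
\end{proof}

\section{Tensors and flags}

\begin{parag}
In this section we work over $\Qb$. A flag $C\in\cF$ is split by a rational cocharacter $\mu_C$ of $G$, acting with weight $j-w/2$ on $C_j/C_{j-1}$. In any representation of $G$, the sum of the weight spaces of weight at most zero depends only on $C$. For a vector $s$ in a representation, let
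\[
Z_s=\{C\in\cF:\ \text{all the }\mu_C\text{-weights of }s\text{ are at most }0\}.
\]
This is a closed subset. For $s\in V^{\otimes l}$, it is the set of flags for which $s$ lies in the step of index $\lfloor lw/2\rfloor$ of the tensor product filtration.

If $s$ is not $G$-invariant, then $Z_s\ne\cF$. Indeed, if $Z_s=\cF$, then all the weights on the span of $Gs$ are at most zero. Their sum is zero, so they all vanish. As $G$ is almost simple, it acts trivially on this span.
\end{parag}

\begin{proposition}\label{finite}
There are finitely many non-invariant vectors $s_1,\dots,s_e$, in representations of $G$, with the following property. For every non-invariant vector $s$ in any representation, $Z_s\subset gZ_{s_i}$ for some $i$ and some $g\in G$.
\end{proposition}

\begin{proof}
We have $C\in Z_s$ if and only if $(2\mu_C)(\tau)s$ has a limit as $\tau\to\infty$. Hence $Z_s\subset Z_{\psi(s)}$ for every equivariant morphism $\psi$ from the closure of $Gs$ to a representation.

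Suppose first that $Gs$ is closed. The stabilizer of $s$ is then a proper reductive subgroup, possibly disconnected. Every such subgroup is conjugate into one of finitely many proper reductive subgroups $G_i$. We recall the reason. Reductive subgroups are rigid, so we may work over $\mathbb{C}$, and then in a compact form of $G$. The closed subgroups form a compact space for the Hausdorff distance. The whole group is an isolated point of this space, because it is semisimple and so has an open set of tuples of topological generators \cite{BG}. The subgroups close to a given closed subgroup are conjugate into it \cite{MZ}. The assertion follows by compactness. Now choose $s_i$ with stabilizer $G_i$. An equivariant map $Gs\to Gs_i$ gives $Z_s\subset gZ_{s_i}$.

Suppose next that $Gs$ is not closed. Choose an equivariant polynomial map $\psi$ whose zero set is the closed orbit in the closure of $Gs$. Then $s'=\psi(s)$ is nonzero, and its orbit closure contains $0$. Fix an invariant norm on weights. Kempf's theorem \cite{Kempf} gives a proper parabolic subgroup $Q$ and a nonzero dominant rational character $\chi$ of $Q$ with the following property: for every maximal torus of $Q$, the restriction of $\chi$ is the point nearest to the origin in the convex hull of the weights of $s'$. Let $s''$ be an eigenvector for $Q$, in an irreducible representation, whose character is a positive multiple of $\chi$.

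Given $C\in Z_{s'}$, choose a maximal torus in the intersection of $Q$ with the stabilizer of $C$, and take $\mu_C$ in this torus. By convexity, $\langle\chi,\mu_C\rangle\le0$. Thus $Z_s\subset Z_{s'}\subset Z_{s''}$. The set $Z_{s''}$ is stable under a Borel subgroup, so it is a union of Schubert cells. Up to translation there are only finitely many such sets, and we add one vector $s''$ to our list for each set that occurs.
\end{proof}

\begin{parag}\label{level}
Consider the following condition on the Hodge numbers.
\begin{itemize}
\item[(L)] The smallest $j$ with $r_j\ne0$ satisfies $j\le(w-3)/2$ and $r_j\ge2$. If $w$ is even, then $r_{w/2}\ne1$.
\end{itemize}
\end{parag}

\begin{proposition}\label{codim}
\begin{enumerate}
\item Under {\rm(L)}, the set $Z_s$ has codimension at least two for every non-invariant $s$.
\item If $w$ is even and $s\in V$ is nonzero, then $Z_s$ has codimension at least $\sum_{j>w/2}r_j$. Up to translation there are at most two such sets.
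\end{enumerate}
\end{proposition}

\begin{proof}
(1) After a projection, we may assume that $s$ is a nonzero vector in an irreducible representation with highest weight $\lambda=(\lambda_1,\lambda_2,\dots)\ne0$, in the usual coordinates. Let $\mu=(\mu_1,\mu_2,\dots)$ be the dominant conjugate of $\mu_C$. Its coordinates are nonnegative, and the last one vanishes in the even orthogonal case. By (L), we have $\mu_1=\mu_2\ge3/2$. Let $m(C)$ be the largest $\mu_C$-weight of $s$. Since $Gs$ spans the representation, a general $C$ satisfies
\[
m(C)=\langle\lambda,\mu\rangle\ge\tfrac32(\lambda_1+\lambda_2).
\]

Suppose that $Z_s$ contains a divisor. This divisor has positive degree on the Schubert curve of some simple root $\alpha$ with $\langle\alpha,\mu\rangle>0$, and so meets every translate of that curve. We have $\langle\alpha,\mu\rangle=1$, because the Hodge numbers have no gaps. Take a translate through a general point $C$, and let $C'$ be a point of $Z_s$ on it. The flags $C$ and $C'$ are fixed by a common maximal torus, in which $\mu_{C'}-\mu_C$ is a coroot conjugate to $\alpha^\vee$.

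In the standard basis $(e_i)$, this coroot has the form $\pm e_i\pm e_j$ or $\pm e_i$. The coroots $\pm2e_i$ of the odd orthogonal group could occur only if $r_{w/2}=1$. Its pairing with any weight of the representation is therefore at most $\lambda_1+\lambda_2$ in absolute value. Hence $m(C')\ge m(C)-(\lambda_1+\lambda_2)>0$, which contradicts $C'\in Z_s$.

(2) The group $G$ has two orbits in $\mathbb{P}(V)$, the quadric and its complement. We have $C\in Z_s$ if and only if $s\in C_{w/2}$. The codimension of $Z_s$ is thus that of the intersection of $\mathbb{P}(C^0_{w/2})$ with the orbit of $s$, inside this orbit. The quadratic form is not zero on $C^0_{w/2}$, and the claim follows.
\end{proof}

\section{Ogus's conjecture}

\begin{definition}
A point $t\in L(\Qb)$ is \emph{$\varepsilon$-exceptional} if, for some $l\ge1$, there is a tensor $s\in\cH_t^{\otimes l}\otimes\Qb$ that is not $G$-invariant and whose reduction lies in the step $C_{\lfloor lw/2\rfloor}$ of the conjugate filtration for every $\fp$ above a set of primes of lower density at least $\varepsilon$.
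\end{definition}

\begin{theorem}\label{thmtensor}
For $u\in U(\Q)$, $h\ge1$ and $0<\varepsilon\le1$, each of the following sets contains at most $c(h/\varepsilon^2)^\kappa$ points with $h(t,u)\le h$:
\begin{enumerate}
\item the set of $\varepsilon$-exceptional points of $L_u(\Q)$;
\item under {\rm(L)}, the set of $\varepsilon$-exceptional points of $L_u(\Qb)$;
\item if $w$ is even and $\sum_{j>w/2}r_j\ge2$, the set of points of $L_u(\Qb)$ that are $\varepsilon$-exceptional with $l=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $s$ is as in the definition, then $Z_s$ is an $\varepsilon$-relation at $t$. By \ref{finite}, so is a translate of one of the sets $Z_{s_i}$, since an inclusion of closed subsets persists modulo large primes. These finitely many proper closed subsets lie in hypersurfaces of a common degree $d$. So (1) follows from \ref{thmA}. Assertions (2) and (3) follow from \ref{codim} and \ref{thmB}.
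\end{proof}

\begin{proposition}\label{hodge}
If $t$ is not $1$-exceptional, then every absolutely Tate class in a tensor power of $\cH_t$, over any number field, is a Hodge class. If $w$ is odd, it is algebraic.
\end{proposition}

\begin{proof}
Let $s\in\cH_t^{\otimes l}$ be such a class. By \ref{mazur}, applied to $X_t^l$, its reductions lie in $C_{lw/2}$ at almost all primes. Hence $s$ is $G$-invariant. By classical invariant theory, the invariants are spanned by the permutations of the tensor products of copies of the following tensors: the dual $\beta\in\cH_t^{\otimes2}$ of the pairing and, if $w$ is even, a generator $\delta$ of $\det\cH_t$.

Up to sign, $\beta$ is the class of the projector. It is algebraic, hence Hodge and absolutely Tate. For $\delta$, we take the de Rham image of a generator of the determinant of the rational Betti realization of $\cH_t(w/2)$. It is a Hodge class. Its self-pairing is a nonzero rational number, which determines it up to sign, so it is defined over a number field. The crystalline comparison isomorphism \cite{Fal} respects the pairings. It therefore also sends the Betti generator to $\pm\delta$, and so $\delta$ is absolutely Tate.

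Thus the invariants have a basis of classes that are both Hodge and absolutely Tate. The coordinates of $s$ in this basis are algebraic numbers fixed by Frobenius at almost all primes. By Chebotarev's theorem, they are rational.
\end{proof}

\begin{parag}\label{proofhyp}
\emph{Proof of Theorem \ref{introhyp}.} Let $\cH$ be the primitive cohomology of the universal smooth hypersurface. It is cut out by the class of the diagonal minus $\frac1d\sum_{i=0}^w\sigma^i\times\sigma^{w-i}$, where $\sigma$ is the hyperplane class. Under our assumptions on $(w,d)$, its monodromy group is Zariski dense in the symplectic or orthogonal group \cite{Beau}, and $r\ge5$ if $w$ is even. By Zariski's theorem, the same holds on every line transverse to the discriminant.

Condition (M) therefore holds for a Lefschetz pencil. It also holds for the universal family, once we choose a basis of the lattice of integral forms whose first vector is the Fermat form. Indeed, the lines $L_u$ are then the pencils through a fixed smooth hypersurface.

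The cohomology of a power of a hypersurface is, through algebraic correspondences, a direct sum of Tate twists of tensor powers of $\cH_t$. By \ref{hodge}, all powers of $X_t$ satisfy Ogus's conjecture when $t$ is not $1$-exceptional.

For (1), the change of basis alters $H$ by a bounded factor. There are $O(H^{m-2})$ integral vectors $u\notin U$ in the box, and they account for $O(H^{m-1})$ forms. Each of the other $O(H^{m-1})$ lines contains boundedly many points outside $B$ and, by \ref{thmtensor}(1), at most $c(\log H)^\kappa$ exceptional points in the box, for $H\ge3$.

The first assertion of (2) follows from \ref{thmtensor}(1). If $w\ge3$ and $d\ge w+3$, then $r_0=\binom{d-1}{w+1}\ge2$, and all the primitive Hodge numbers are at least $r_0$. Hence (L) holds, and \ref{thmtensor}(2) gives the second assertion.

For (3), a surface of Picard number greater than one has a nonzero primitive algebraic class. This class is absolutely Tate, and it is not $G$-invariant. Since $r_2=\binom{d-1}{3}\ge2$, we conclude by \ref{mazur} and \ref{thmtensor}(3). \qed
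\end{parag}

\begin{thebibliography}{99}
\bibitem{And89} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.
\bibitem{And96} Y. Andr\'e, Pour une th\'eorie inconditionnelle des motifs, Publ. Math. IH\'ES 83 (1996).
\bibitem{And04} Y. Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses 17, 2004.
\bibitem{BKU} G. Baldi, B. Klingler, E. Ullmo, On the distribution of the Hodge locus, Invent. Math. 235 (2024).
\bibitem{Beau} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in Math. 1194, 1986.
\bibitem{BO} P. Berthelot, A. Ogus, \emph{Notes on crystalline cohomology}, Princeton, 1978.
\bibitem{BB} D. Bertrand, F. Beukers, \'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es, Ann. Sci. \'ENS 18 (1985).
\bibitem{Bost} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES 93 (2001).
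\bibitem{BG} E. Breuillard, T. Gelander, On dense free subgroups of Lie groups, J. Algebra 261 (2003).
\bibitem{CT} A. Cadoret, A. Tamagawa, A uniform open image theorem for $\ell$-adic representations II, Duke Math. J. 162 (2013).
\bibitem{CC} D. V. Chudnovsky, G. V. Chudnovsky, Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations, Lecture Notes in Math. 1135, 1985.
\bibitem{Fal} G. Faltings, Crystalline cohomology and $p$-adic Galois representations, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins, 1989.
\bibitem{Fer1} S. Fersi, Local logarithmic Cartier transform, arXiv:2609.25172.
\bibitem{Fer2} S. Fersi, A topos-theoretic approach to the logarithmic Cartier transform, arXiv:2609.27549.
\bibitem{Fer3} S. Fersi, Indexed logarithmic Cartier transform, arXiv:2610.07543.
\bibitem{GW} A. Ghosh, K. Ward, The number of roots of polynomials of large degree in a prime field, arXiv:1210.1893.
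\bibitem{HB} D. R. Heath-Brown, An estimate for Heilbronn's exponential sum, in \emph{Analytic number theory}, Vol. 2, Birkh\"auser, 1996.
\bibitem{Kato} K. Kato, Logarithmic structures of Fontaine--Illusie, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins, 1989.
\bibitem{Katz70} N. Katz, Nilpotent connections and the monodromy theorem, Publ. Math. IH\'ES 39 (1970).
\bibitem{Katz72} N. Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), Invent. Math. 18 (1972).
\bibitem{Kempf} G. Kempf, Instability in invariant theory, Ann. of Math. 108 (1978).
\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, 1973.
\bibitem{Masser} D. Masser, Specializations of endomorphism rings of abelian varieties, Bull. Soc. Math. France 124 (1996).
\bibitem{MP} D. Maulik, B. Poonen, N\'eron--Severi groups under specialization, Duke Math. J. 161 (2012).
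\bibitem{MZ} D. Montgomery, L. Zippin, A theorem on Lie groups, Bull. Amer. Math. Soc. 48 (1942).
\bibitem{Ogus} A. Ogus, Hodge cycles and crystalline cohomology, Lecture Notes in Math. 900, 1982.
\bibitem{OV} A. Ogus, V. Vologodsky, Nonabelian Hodge theory in characteristic $p$, Publ. Math. IH\'ES 106 (2007).
\bibitem{Rosen} J. Rosen, A finite analogue of the ring of algebraic numbers, J. Number Theory 208 (2020).
\bibitem{Sal} P. Salberger, Counting rational points on projective varieties, Proc. London Math. Soc. 126 (2023).
\bibitem{Ste} J. Steenbrink, Limits of Hodge structures, Invent. Math. 31 (1976).
\bibitem{Tang} Y. Tang, Cycles in the de Rham cohomology of abelian varieties over number fields, Compositio Math. 154 (2018).
\end{thebibliography}

\end{document}
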